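\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ord}{\mathbf o}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\arcs}{\mathbf a}
\newcommand{\cf}{\widehat{\mathit{CF}}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Sharp bounds on the spectral order of contact 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Heegaard Floer spectral order of a contact 3-manifold from both sides. It is infinite for strongly fillable contact structures, and in general it is at least the complexity of the simplest surface spanning closed Reeb orbits. It is at most $k$ in the presence of a planar $k$-torsion domain whose planar piece is not glued to itself. As an application, every non-negative integer is the spectral order of infinitely many contact 3-manifolds with vanishing Ozsv\'ath--Szab\'o contact class.
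\end{abstract}
\maketitle

\section{Introduction}

This article determines the range of the \emph{spectral order} $\ord(M,\xi)\in\Z_{\geq0}\cup\{\infty\}$, an invariant of closed contact 3-manifolds due to Kutluhan, Mati\'c, Van Horn-Morris and Wand \cite{KMVW}. The invariant records when the Ozsv\'ath--Szab\'o contact class $\hat c(\xi)$ dies in a spectral sequence that sorts holomorphic curves by their topology. By the main theorem of \cite{KMVW}, it vanishes on overtwisted structures, is infinite on Stein fillable ones, and can be read off from any supporting open book. We strengthen the first two statements and add a lower bound in terms of Reeb dynamics.

For a contact form $\lambda$, let $\kappa(\lambda)\in\Z_{\geq0}\cup\{\infty\}$ be the infimum of $g+p-1$ over all continuous maps into $M$ of a compact connected oriented surface, of genus $g$ with $p\geq1$ boundary circles, each of which traverses a closed Reeb orbit positively. Multiply covered orbits are allowed.

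\begin{theorem}\label{thm:main}
The spectral order of a closed connected contact 3-manifold $(M,\xi)$ obeys the following bounds:
\begin{itemize}
\item $\ord(M,\xi)\leq k$ if $(M,\xi)$ contains a planar $k$-torsion domain whose planar piece is not glued to itself. In this case $\hat c(\xi)=0$.
\item $\ord(M,\xi)=\infty$ if $(M,\xi)$ is strongly symplectically fillable.
\item $\ord(M,\xi)\geq\kappa(\lambda)$ for every contact form $\lambda$ for $\xi$.
\end{itemize}
\end{theorem}

Planar torsion is Wendl's hierarchy of local filling obstructions \cite{Wen}, whose level $0$ is overtwistedness. The first bullet point answers Question 1.7 of \cite{KMVW} except for self-glued planar pieces. It covers Giroux torsion and the $S^1$-invariant examples of \cite{Wen,LW}. The third bullet point is the case of a trivial cobordism in the next statement.

\begin{theorem}\label{thm:cob}
If an exact symplectic cobordism has concave end $(M_-,\xi_-)$ and convex end $(M,\xi)$, then $\kappa(\lambda_-)\leq\ord(M,\xi)$ for every contact form $\lambda_-$ for $\xi_-$.
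\end{theorem}

The upper and lower bounds meet for every $k$.

\begin{theorem}\label{thm:values}
For each integer $k\geq0$ there are infinitely many pairwise non-diffeomorphic closed contact 3-manifolds with $\hat c(\xi)=0$ and $\ord(M,\xi)=k$.
\end{theorem}

Conjecture 1.4 of \cite{KMVW} predicts that infinitely many positive integers occur, and Theorem \ref{thm:values} proves it. As far as we know, no value other than $0$ and $\infty$ had been established. The value $1$ already occurs on the 3-torus.

\begin{cor}\label{cor:giroux}
If $(M,\xi)$ has Giroux torsion, then $\ord(M,\xi)\leq1$. Equality holds if some contact form for $\xi$ has no contractible Reeb orbit. In particular, $\ker(\cos nz\,dx+\sin nz\,dy)$ on $(\R/2\pi\Z)^3$ has spectral order $1$ for every $n\geq2$.
\end{cor}

The previous bound for Giroux torsion was $2$, due to Juh\'asz and Kang \cite{JK}, who record the bound $1$ as a conjecture. An algorithmic approach to upper bounds is given in \cite{KMVW2}. Earlier Heegaard Floer proofs that $\hat c(\xi)=0$ for certain kinds of planar torsion appear in \cite{GHV,Mas}. Ghiggini \cite{Ghi} showed that strong fillability implies $\hat c(\xi)\neq0$. This does not give the second bullet point, since \cite[\S5]{KMVW} has an example with $\hat c(\xi)\neq0$ and $\ord=0$.

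Our results parallel those of Latschev and Wendl on algebraic torsion in symplectic field theory, and of Hutchings in embedded contact homology \cite{LW}; see \cite{Zho} for recent work on that side. No comparison between those invariants and $\ord$ is used here, but several ideas are borrowed. The lower bounds come from counting curves in a version of the open--closed cobordism of Colin, Ghiggini and Honda \cite{CGH}. Colin, Honda and Tian \cite{CHT} used this strategy to show that the vanishing of their higher-dimensional contact class obstructs Liouville fillings and forces a closed Reeb orbit. What we add is control of the filtration and the treatment of non-exact fillings. The upper bound comes from an explicit chain modeled on Wendl's generator with one hyperbolic and $k$ elliptic orbits \cite{Wen}. The curves that it bounds are counted by extending the slit argument for annuli in \cite[\S9]{OS2}.

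\subsection*{Future considerations}
We fall short of two natural statements.

\begin{ques}
Does the first bullet point of Theorem \ref{thm:main} hold when the planar piece is glued to itself?
\end{ques}

\noindent In that case two ends of the planar curve lie on one torus. Our chain uses the arcs near each torus only once, so it does not apply.

\begin{ques}
Can $\kappa(\lambda_-)$ be replaced by $\ord(M_-,\xi_-)$ in Theorem \ref{thm:cob}?
\end{ques}

\subsection*{Organization}
\begin{itemize}
\item[\bf\S\ref{sec:def}] We fix conventions and list the results that we quote.
\item[\bf\S\ref{sec:lower}] We prove Theorem \ref{thm:cob} and the last two bullet points of Theorem \ref{thm:main}.
\item[\bf\S\ref{sec:upper}] We prove the first bullet point and Corollary \ref{cor:giroux}.
\item[\bf\S\ref{sec:ex}] We construct the examples for Theorem \ref{thm:values}.
\end{itemize}

\section{Definitions}\label{sec:def}

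\subsection{Background}
Coefficients are in $\F=\Z/2$. Let $(S,\phi)$ be an open book supporting $(M,\xi)$, with the convention $(p,1)\sim(\phi(p),0)$. Let $\arcs=\{a_1,\dots,a_N\}$ be disjoint properly embedded arcs in $S$, and let $b_i$ be the push-off of $a_i$ whose endpoints move forward along $\partial S$.

The Heegaard surface $\Sigma$ of \cite{HKM} is the double of $S$. In one half, which we identify with $S$, the curves $\alpha_i$ and $\beta_i$ are $a_i$ and $\phi(b_i)$. We orient $\Sigma$ to agree with this half. In the other half they are $a_i$ and $b_i$. There they cross at a \emph{contact point} $x_i$ and cut out two thin \emph{strips}, one at each end of $a_i$. All other regions of that half contain basepoints. The generator $\x_\xi=\{x_1,\dots,x_N\}$ represents $\hat c(\xi)$ when $\arcs$ contains a basis.

The boundary of a domain from $\y$ to $\y'$ runs from $\y$ to $\y'$ along the $\alpha_i$, and back along the $\beta_i$. At $x_i$ the strips are the two quadrants of terminal type.

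\begin{lem}\label{lem:paths}
Let $D$ be a non-negative domain from $\y$ to $\y'$. If $x_i\in\y$, then $x_i\in\y'$ and $\partial D$ has no part on $\alpha_i\cup\beta_i$. Otherwise $\partial D$ meets each of $a_i$ and $\phi(b_i)$ in an embedded, possibly constant, path. These paths reach $\partial S$ only if $x_i\in\y'$, and then they do so at the same end of the arc.
\end{lem}

\begin{proof}
The multiplicities $m_1,m_2\geq0$ of the two strips are also the multiplicities of $\partial D$ at the two ends of $a_i$ and of $\phi(b_i)$. The corner condition at $x_i$ reads $m_1+m_2=[x_i\in\y']-[x_i\in\y]$.
\end{proof}

In particular these diagrams are admissible. We may picture $x_i$ as lying at either endpoint of $a_i$.

\subsection{The filtered chain complex}
We use Lipshitz's cylindrical formulation \cite{Lip}. A generator $\y$ determines a permutation, and $|\y|$ denotes its number of cycles. For a curve $C$ from $\y$ to $\y'$ counted by the differential, with its trivial strips included, the number
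\begin{equation}\label{eq:J}
J_+(C)=N-\chi(C)+|\y|-|\y'|
\end{equation}
is even and non-negative. Let $\partial_\hbar$ be the differential on $\cf[\hbar]$ that counts $C$ with weight $\hbar^{J_+(C)/2}$. Written out, the definition in \cite[\S2.3]{KMVW} says that
\begin{equation}\label{eq:o}
o(S,\phi,\arcs)\leq k\iff \partial_\hbar b\equiv\hbar^k\x_\xi \pmod{\hbar^{k+1}}\ \text{ for some }b\in\cf[\hbar].
\end{equation}
The spectral order $\ord(M,\xi)$ is the minimum of $o(S,\phi,\arcs)$ over supporting open books and collections $\arcs$ containing a basis.

Any collection $\arcs$, with or without a basis, defines a partial open book \cite{HKM2} for a submanifold $M_\arcs\subset M$ with convex boundary. It is the union of a thickened page and a neighborhood of the discs swept out by $\arcs$. After shrinking slightly, $M_\arcs$ avoids every binding component that contains no endpoint of $\arcs$. Its sutured Floer complex is the complex above, and \eqref{eq:o} is also the definition used in \cite{JK}. We quote the following facts.
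\begin{enumerate}
\item[(F1)] The number $o(S,\phi,\arcs)$ is unchanged by isotopy of $\phi$ and by change of generic almost complex structure \cite[Propositions 3.1 and 3.2]{KMVW}.
\item[(F2)] Legendrian surgery does not decrease $\ord$ \cite[Theorem 1.2]{KMVW}. If $\hat c$ vanishes after the surgery, it vanishes before \cite{OS3}.
\item[(F3)] If $M_\arcs$ embeds in a closed contact manifold $(M',\xi')$, then $\ord(M',\xi')\leq o(S,\phi,\arcs)$ \cite[Theorem 1]{JK}. If $\x_\xi$ is a boundary at $\hbar=1$, then $\hat c(\xi')=0$ \cite[Theorem 4.5]{HKM2}.
\end{enumerate}

\subsection{Planar torsion}
\emph{Blowing up} a binding component replaces it with a pre-Lagrangian boundary torus foliated by meridians. A \emph{binding sum} blows up two binding components and glues the two tori, matching the page boundaries. The glued torus is an \emph{interface torus}.

\begin{defn}[\cite{Wen}]
A \emph{planar $k$-torsion domain} is a connected contact manifold obtained from two or more connected open books by binding sums and further blow-ups, subject to two conditions. First, one of the open books, the \emph{planar piece}, has a planar page $P$ with $k+1$ boundary components and does not meet the boundary of the domain. Second, the domain does not consist of exactly two open books with diffeomorphic pages, each binding component of either one being summed with a component of the other.

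We say that the planar piece is \emph{glued to itself} if two of its binding components are summed with each other.
\end{defn}

Giroux torsion yields a planar $1$-torsion domain that is a thickened torus, with a smaller thickened torus as planar piece \cite[Theorem 3]{Wen}. This planar piece is not glued to itself.

\section{Lower bounds on $\ord$}\label{sec:lower}

In this section $W$ is either a strong filling of $(M,\xi)$ or an exact cobordism as in Theorem \ref{thm:cob}. Fix an integer $k\geq1$, with $k\leq\kappa(\lambda_-)$ in the second case. Fix $(S,\phi,\arcs)$ with $\arcs$ containing a basis. Let $\mathbb K$ be the Novikov field over $\F$, with variable $T$.

\begin{prop}\label{prop:aug}
For a suitable isotopy of $\phi$ and a suitable generic almost complex structure, there is an $\F[\hbar]$-linear map $\epsilon\colon\cf[\hbar]\to\mathbb K[\hbar]/(\hbar^k)$ with $\epsilon\circ\partial_\hbar=0$ and $\epsilon(\x_\xi)=1$.
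\end{prop}

\subsection{The cobordism}
Choose a 1-form $\sigma$ on $S$ that is positive on $\partial S$ and has $d\sigma>0$. We isotope $\phi$ so that
\[\phi^*\sigma=\sigma+d\psi,\qquad \psi=0\text{ near }\partial S.\]
This is Giroux's correction. First make $\phi$ area preserving by Moser's argument. Then precompose it with the time-one flow of the field $Y$ defined by $\iota_Yd\sigma=\sigma-\phi^*\sigma$. The function $\psi$ is the integral of $\sigma(Y)$ along this flow.

Let $\Sigma^\circ$ be $\Sigma$ minus small discs about the basepoints, and put $U=\Sigma^\circ\smallsetminus\operatorname{int}S$. Extend $\phi$ by the identity over $U$, and extend $\sigma$ with $d\sigma>0$. By adding closed forms supported in $U$, arrange that $\int_{\alpha_i}\sigma=0$ for all $i$. Choose $b_i$ so that its double $\alpha_i'$ is the graph over $\alpha_i$ of the differential of a small function with two critical points. Scaling this function gives an exact isotopy from $\alpha_i$ to $\alpha_i'$. It fixes $x_i$, and within $U$ it stays in the strips. Note that $\beta_i=\phi(\alpha_i')$.

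Use polar coordinates $(r,\theta)$ on $\C$, with $\theta\in\R/\Z$. Let $\pi\colon Z\to\C$ be the $\Sigma^\circ$-bundle over $\C\smallsetminus\{0\}$ with monodromy $\phi$, extended over $0$ as a product on a neighborhood of $U$. On $Z$ put
\[\Theta=\sigma+d(\eta(\theta)\psi)+\nu(r)\,d\theta .\]
Here $\eta$ rises from $0$ to $1$ on $(\frac12,1)$. The function $\nu$ is bounded and strictly increasing, and is a large multiple of $r^2$ for $r\leq1$. Then $d\Theta$ is symplectic.

Consider the region where $r\leq1$ and the fiber coordinate lies in $S$, with its corner rounded. Its boundary is of contact type, and $\Theta$ restricts there to a Thurston--Winkelnkemper form for $(S,\phi)$. Replace this region by $W$, rescaled and with a collar added so that the Liouville forms match. If $W$ is a cobordism, also attach a negative cylindrical end.

Let $B=\{r\leq2\}\cup\{0\leq\theta\leq\frac12\}$ with its corners rounded. Let $X$ be the union of $W$ with the remaining part of $Z$ over $B$. It contains $U\times B$, and it has a strip-like end $[s_0,\infty)\times[0,1]\times\Sigma^\circ$ with $t=2\theta$ as the middle coordinate.

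Define $L_i\subset\pi^{-1}(\partial B)$ by starting with $\alpha_i$ over $t=1$ and transporting it along $\partial B$, inserting the isotopy to $\alpha_i'$ over a compact segment. Over $t=0$ it becomes $\beta_i$. After adding a $C^1$-small term to $\Theta$ near that segment, the $L_i$ are disjoint Lagrangian cylinders on which $\Theta$ has a bounded primitive. Extend $\Theta$ over $W$ so that the symplectic form on $X$ is
\[\Omega=d\Theta+\omega_0,\]
where $\omega_0$ is closed and supported in the interior of $W$. For a cobordism we take $\omega_0=0$.

We use a tame almost complex structure $J$ that is generic subject to four conditions:
\begin{itemize}
\item it is a product on $U\times B$;
\item $\pi$ is holomorphic near $\pi^{-1}(\partial B)$;
\item along the strip-like end it converges exponentially to a generic structure of the kind used in \cite{Lip}, split over $U$;
\item on the negative end, if there is one, it is cylindrical for a nondegenerate contact form close to a multiple of $\lambda_-$.
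\end{itemize}
The last form is specified in the proof of Lemma \ref{lem:compact}.

\subsection{Holomorphic curves}
Let $\M(\y)$ be the space of embedded $J$-holomorphic curves $u\colon F\to X$ with the following properties. The source $F$ is a compact Riemann surface with $N$ boundary punctures and no closed components. Its boundary consists of $N$ arcs, one mapped to each $L_i$. The punctures are asymptotic to the chords $[0,1]\times\{y\}$ with $y\in\y$. The image avoids $\partial\Sigma^\circ\times B$. In particular $u$ has no negative ends.

The arc on $L_i$ joins the puncture on $\alpha_i$ to the puncture on $\beta_i$. So the boundary circles of $F$ correspond to the cycles of $\y$. If the components of $F$ have genera $g_j$ and $p_j$ boundary circles, put
\begin{equation}\label{eq:ell}
\ell(u)=\sum_j(g_j+p_j-1)=\tfrac12\big(|\y|-\chi(F)\big)\geq0,\qquad w(u)=\int_Fu^*\omega_0 .
\end{equation}

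\begin{lem}\label{lem:const}
Over the interior of $U$, every curve in $\M(\y)$ lies over the closed strips. A component with a puncture at $x_i$ is the section $\{x_i\}\times B$, which is regular of index $0$.
\end{lem}

\begin{proof}
Let $V$ be a component of the complement of the closed strips in $U\smallsetminus\partial S$. The projection $u^{-1}(V\times B)\to V$ is proper and holomorphic. It is nowhere locally constant, since every component of $F$ has boundary on some $L_i$. So it is onto unless its domain is empty. As $V$ meets $\partial\Sigma^\circ$, its domain is empty.

Near a puncture at $x_i$, the projection to $U$ is holomorphic with boundary on $\alpha_i$ and $\beta_i$. If it were nonconstant, it would cover a quadrant of initial type, which lies outside the strips. So it is constant, and unique continuation identifies the component.

The normal operator of the section is $\bar\partial$ on $B$, with boundary lines turning through an angle less than $\pi$. Its index is therefore $0$ or $1$. A nonzero element of the kernel would be a bounded holomorphic function covering an entire sector of initial type, by the argument just given. So the operator is injective, and hence bijective.
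\end{proof}

Every other component has a puncture away from $U$. Near that puncture it is injective and $J$ is generic, so it is regular.

\begin{lem}\label{lem:compact}
Consider curves $u\in\M(\y)$ with $\ell(u)<k$ and with $w(u)$ bounded above. Those of index $0$ are finite in number. Those of index $1$ form a 1-manifold. Its ends correspond to pairs $(C,u')$, where $C$ is a curve from $\y$ to some $\y'$ counted by $\partial_\hbar$ and $u'\in\M(\y')$ has index $0$. At such an end,
\[\ell(u)=\tfrac12J_+(C)+\ell(u'),\qquad w(u)=w(u').\]
\end{lem}

\begin{proof}
Stokes' theorem bounds the area by a constant plus $w(u)$, and \eqref{eq:ell} bounds the topology. Lemma \ref{lem:const} keeps the curves away from $\partial\Sigma^\circ\times B$. By \cite{BEHWZ} and \cite[\S7]{Lip}, any sequence has a subsequence converging to a building. This has a main level in $X$, upper levels in $\R\times[0,1]\times\Sigma^\circ$, and possibly lower levels in $\R\times M_-$.

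\emph{The boundary.} Exactness excludes nonconstant components contained in fibers. On any other nonconstant component, the open mapping theorem and the Hopf lemma apply to the projection $\pi$. They show that no interior point maps to $\partial B$, and that the boundary maps to $\partial B$ by an orientation-preserving immersion. The total degree on each $L_i$ is one. So the nonconstant components have exactly one boundary arc on each $L_i$, and it is embedded. Hence those with boundary are simple, and no boundary node joins two nonconstant branches. The same holds in the upper levels.

\emph{Lower levels.} Here $W$ is exact. Stokes' theorem bounds the period of every Reeb orbit in the building by a constant that does not depend on the nondegenerate perturbation of $\lambda_-$. By Arzel\`a--Ascoli, we may fix a perturbation so small that all its closed orbits within this bound are freely homotopic to closed orbits of $\lambda_-$.

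Suppose there is a lower level. A connected component of the lowest one has no negative ends. Let it have arithmetic genus $g$ and $p\geq1$ positive ends. Then $g+p-1\geq\kappa(\lambda_-)\geq k$.

This component corresponds to a subsurface $F'$ of a component $F_j$ of $F$. Every nonconstant curve in a lower level has a positive end. By exactness, every nonconstant curve in the main level has boundary. So each component of $F_j\smallsetminus F'$ meets $\partial F_j$. Glue a sphere with $p_j$ holes to $F_j$. The result is a closed surface of genus $g_j+p_j-1$ in which $F'$ has connected complement. Hence $g+p-1\leq g_j+p_j-1\leq\ell(u)<k$, a contradiction.

\emph{Nodes.} In dimension four, the index is $-\chi$ plus an additive function of the homology class. A closed simple curve must pass through the interior of $W$, so it has non-negative index. By Riemann--Hurwitz, so do all its covers. Components with boundary have non-negative index, and each nontrivial upper level has index at least one.

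Normalizing an interior node between nonconstant branches raises $\chi$ by $2$. Removing a connected cluster of constant components raises $\chi$ by at least $2$, by stability. For a cluster with boundary this uses the first step: the cluster is attached at a single boundary node, so it has one boundary circle and positive genus. Thus any node or constant component forces the index of $u$ to be at least $2$.

It follows that a sequence of index $0$ converges to a smooth curve. A sequence of index $1$ converges to a smooth curve, or breaks once into levels $C$ and $u'$ of index $1$ and $0$. The limits are embedded, because double points and singular points of simple curves persist by positivity of intersections \cite{MW}. Conversely, each pair $(C,u')$ glues to a unique end consisting of embedded curves \cite[Appendix A]{Lip}. Finally $\chi(F)=\chi(C)+\chi(u')-N$, so the formula for $\ell$ follows from \eqref{eq:J} and \eqref{eq:ell}.
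\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aug}]
Define
\[\epsilon(\y)=\sum_u\hbar^{\ell(u)}T^{w(u)},\]
summing over $u\in\M(\y)$ of index $0$ with $\ell(u)<k$. By Lemma \ref{lem:compact} the sum lies in $\mathbb K[\hbar]/(\hbar^k)$. Counting ends of the index $1$ moduli spaces, on which $\ell$ and $w$ are locally constant, gives $\epsilon\circ\partial_\hbar=0$. By Lemma \ref{lem:const}, $\M(\x_\xi)$ consists of a single curve, with $\ell=w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob} and of the last two bullet points of Theorem \ref{thm:main}]
Suppose $\partial_\hbar b\equiv\hbar^{k-1}\x_\xi$ modulo $\hbar^k$. Applying $\epsilon$ gives $\hbar^{k-1}=0$ in $\mathbb K[\hbar]/(\hbar^k)$, which is false. By \eqref{eq:o} and (F1), $o(S,\phi,\arcs)\geq k$. This holds for every $(S,\phi,\arcs)$, and for a filling it holds for every $k$.
\end{proof}

\section{Upper bounds on $\ord$}\label{sec:upper}

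\subsection{An open book for a planar torsion domain}
Let $Q$ be $\R^2\cup\{\infty\}$ minus small discs about $(-1,0)$, $(1,0)$, $(0,-1)$ and $(0,1)$. Call its boundary circles $\delta,\delta',d,d'$, in that order. Let $c$ be the line of slope $-1$ through the origin, which separates $\delta\cup d$ from $\delta'\cup d'$. A prime will denote the image under rotation by $\pi$ about the origin. We write $\tau$ for a right-handed Dehn twist.

Open books for binding sums were described by Klukas \cite{Klu}. We need the following form.

\begin{lem}\label{lem:sum}
The binding sum along two boundary components of a possibly disconnected page is supported by the open book obtained by gluing these components to $d,d'\subset\partial Q$. The monodromy is $\tau_\delta\tau_{\delta'}\tau_c^{-2}$ on $Q$. Elsewhere it is the old monodromy, up to twists about $d$ and $d'$. The other binding components are unchanged.
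\end{lem}

\begin{proof}
Near the interface torus $\{s=0\}$, an adapted contact form is $f_1(s)\,d\theta_1+f_2(s)\,d\theta_2$. Here $f_1>0$, $f_1'$ has the sign of $-s$, $f_2(0)=0$ and $f_2'<0$. The pages are the level sets of $\theta_2$ for $s<0$ and of $-\theta_2$ for $s>0$. The Reeb field is a positive multiple of $-f_2'\partial_1+f_1'\partial_2$.

Rescale the form near $s=0$, keeping the sign of $f_1'$, so that the Reeb direction is $\partial_1+\partial_2$ on a thin layer to the left of $0$ and $\partial_1-\partial_2$ on a thin layer to the right. Between the layers use the level sets of $\theta_1$ as pages.

The Reeb orbits fiber each layer over an annulus. The two circle-valued functions on its sides each have degree one on the orbits, so their difference descends to the annulus. After removing one orbit we can interpolate between them. The new pages are pairs of pants transverse to the Reeb field, with the removed orbit as binding. By Stokes' theorem on these thin pants, the Reeb field is positively tangent to the binding. Since the flow on the layer is a circle action, the monodromy there is a positive twist about the new boundary component.

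Between the layers, the return map shears $\theta_2$ by $f_1'/|f_2'|$, which goes from $1$ to $-1$. The page is oriented by $d\theta_2\wedge ds$, so this is $\tau_c^{-2}$.
\end{proof}

Take a planar $k$-torsion domain in $(M,\xi)$ whose planar piece is not glued to itself, and apply Lemma \ref{lem:sum} at all its interface tori. We obtain a connected open book $(S,\phi)$ and a sublink $K$ of its binding, such that the complement of $K$ is the interior of the domain.

Let $d_0,\dots,d_k$ be the boundary components of $P\subset S$. Call $i$ \emph{summed} if $d_i$ is attached to a copy $Q_i$ of $Q$. We may assume that $0$ is summed. If $i$ is not summed, enlarge $S$ by a collar $Q_i$ between $d_i$ and a boundary circle $\delta_i$. By an isotopy that puts compensating twists in the adjacent pieces, arrange that
\begin{equation}\label{eq:mon}
\phi|_{Q_i}=\tau_\delta\tau_{\delta'}\tau_c^{-2}\tau_d\tau_{d'}\ \text{ if $i$ is summed},\qquad \phi|_{Q_i}=\tau_{\delta_i}^2\ \text{ otherwise}.
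\end{equation}
The rest of $S$ consists of $\phi$-invariant connected surfaces $R$ attached along the circles $d_i'$. Write $\bar R$ for $R$ with its boundary capped off.

\begin{lem}\label{lem:reduce}
In proving the first bullet point of Theorem \ref{thm:main}, we may assume that each $R$ is of one of two types:
\begin{itemize}
\item[(A)] $R$ contains a component of $\partial S$ that is not in $K$;
\item[(B)] $R$ is disjoint from $\partial S$, has positive genus, and $\phi$ acts nontrivially on $H_1(\bar R)$.
\end{itemize}
\end{lem}

\begin{proof}
If $R$ meets $\partial S$ only in $K$, stabilize positively along a boundary-parallel arc. This adds a binding component and does not change the transverse link $K$.

If $R$ is disjoint from $\partial S$, it is a page of one of the original open books, and all its boundary components are summed with $P$. Suppose it is planar. By the second condition in the definition, it has fewer than $k+1$ boundary components. So $R$ is the page of a planar piece of lower order that is not glued to itself, and we conclude by induction on $k$.

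Suppose instead that $R$ has positive genus and that $\phi$ acts trivially on $H_1(\bar R)$. Perform Legendrian surgery on a nonseparating curve in $R$. This takes place inside the domain and composes $\phi$ with a Dehn twist. By (F2) it suffices to treat the surgered manifold.
\end{proof}

In $Q$, let $a$ be the segment of the horizontal axis from $\delta$ to $\delta'$, and let $\bar a$ be the rest of that axis. Let $\gamma$ be the segment from $\delta$ to $d$. In a collar $Q_i$, let $\gamma$ be a spanning arc. We choose the following disjoint arcs $\arcs$ in $S$.
\begin{itemize}
\item The copy $a_0$ of $a$ in $Q_0$.
\item For each $i\geq1$, an arc $\gamma_i$ that starts as $\gamma\subset Q_i$, crosses $P$, and ends on $\delta_0$.
\item For each summed $i\geq1$, the arcs $a_i,\bar a_i\subset Q_i$, and an arc $\gamma_i'$ that starts as $\gamma'\subset Q_i$ and continues into the adjacent surface $R$.
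\end{itemize}
If $R$ has type (A), then $\gamma_i'$ ends on $\partial S\smallsetminus K$ inside $R$. If $R$ has type (B), choose one adjacent index $r\geq1$, if there is any, and call it a \emph{root}. All the arcs $\gamma_i'$ entering $R$ then leave through $d_r'$ and end on $\delta_r'$. We choose $\gamma_r'$ so that $\gamma_r'\cap R$ represents a class in $H_1(\bar R)$ that is not fixed by $\phi$.

No endpoint of $\arcs$ lies on $K$, so $M_\arcs$ embeds in $M$.

\begin{prop}\label{prop:chain}
For this collection of arcs there is a chain $b$ with $\partial_\hbar b=\hbar^k\x_\xi$.
\end{prop}

By \eqref{eq:o}, Lemma \ref{lem:reduce} and (F3), Proposition \ref{prop:chain} implies the first bullet point of Theorem \ref{thm:main}. Corollary \ref{cor:giroux} follows from the first and third bullet points, since $\kappa(\lambda)=0$ exactly when $\lambda$ has a contractible orbit. It remains to prove the proposition.

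\subsection{Local domains}
We now write $\phi(a)$ for the image of the push-off of $a$, and similarly for the other arcs.

To describe these images in $Q$, we use auxiliary arcs. Let $\rho_1$ and $\rho_2$ be parallel copies of $\gamma$, on the side of $a$ and on the side of $\bar a$ respectively. Let $\rho_3$ be the segment from $\delta'$ to $d$. A crossing of $\rho_j$ is positive if $d$ is on the left, and a crossing of $\rho_j'$ is positive if $d'$ is on the left.

Draw the images under \eqref{eq:mon}, and remove the two bigons between $\phi(a)$ and $\bar a$ by an isotopy. Read from $\delta$, the images are
\begin{equation}\label{eq:words}
\begin{aligned}
\phi(a)&:\ \rho_1\,[u_1]\,\rho_2\rho_3\,[h]\,\rho_3'^{-1}\rho_2'^{-1}\,[u_1']\,\rho_1'^{-1},\\
\phi(\bar a)&:\ \rho_3'\,[u_3']\,\rho_1\,[\gamma]\,\rho_2\rho_3\,[a]\,\rho_3'^{-1}\,[\bar h]\,\rho_3\,[a]\,\rho_3'^{-1}\rho_2'^{-1}\,[\gamma']\,\rho_1'^{-1}\,[u_3]\,\rho_3^{-1},\\
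\phi(\gamma)&:\ \rho_2\,[u_2]\,\rho_3'\,[a]\,\rho_1\,[\gamma]\,\rho_2\rho_3\rho_1\,[q].
\end{aligned}
\end{equation}
Brackets mark intersections with $a,\bar a,\gamma,\gamma'$. An unnamed intersection is labeled by the arc crossed. The named ones are
\[u_1\in\gamma,\qquad u_2\in\bar a,\qquad u_3\in a,\qquad h=0\in a,\qquad \bar h=\infty\in\bar a,\]
and their rotations. The symbol $q$ stands for the place where $\gamma$ and $\phi(\gamma)$ leave $Q$ side by side. Thus $\phi(a)$ is an S-shaped curve with one lobe around $d$ and one around $d'$. Starting from $\delta$, the named points on $a$ occur in the order $u_3',h,u_3$, and those on $\bar a$ in the order $u_2,\bar h,u_2'$.

Put
\[E=\{u_1,u_2,u_3\},\qquad E'=\{u_1',u_2',u_3'\}.\]
Each is a single 3-cycle. Whenever we name only some points of a generator, the remaining arcs carry their contact points. We write $x_a,x_{\bar a},x_\gamma$ for contact points pictured on $\delta$, and $x_a',x_{\bar a}'$ for those pictured on $\delta'$.

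The following regions of $Q$ are embedded.
\begin{itemize}
\item The annulus $O$ between $d$ and the loop formed by $\phi(a)$ and $a$ from $\delta$ to $h$. The annulus $\bar O$ is defined likewise from $\bar a$ and $\bar h$. Each has two acute corners.
\item The hexagon $H$ with acute corners $h,u_1,x_\gamma,u_2,x_{\bar a}',u_3$. It is the lower half-plane minus $O$, trimmed near $\delta$ and $\delta'$.
\item The hexagon $\bar H$ with acute corners $x_a',u_1,x_\gamma,u_2,\bar h,u_3$. It is the image under $\phi$ of the lower half-plane, minus $\bar O$, trimmed in the same way.
\end{itemize}
From these we form three embedded annuli around $d$, each with exactly one obtuse corner. At an obtuse corner the two edges continue into the interior, and we call these continuations the \emph{cuts}.
\begin{equation}\label{eq:annuli}
\begin{array}{l|c|c|l|l}
\text{annulus}&\text{from}&\text{obtuse corner}&\alpha\text{-cut}&\beta\text{-cut}\\\hline
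A_1=H+O&E&u_1&\text{along }\gamma\text{, exits }d&\text{ends at }h\\
A_2=H'+O=\bar H'+\bar O&E'&u_3'&\text{ends at }h&\text{ends at }\bar h\\
A_3=\bar H+\bar O&E&u_2&\text{ends at }\bar h&\text{along }\phi(\gamma)\text{, exits }d
\end{array}
\end{equation}
A cut ending at $h$ splits off a hexagon and leaves $O$. A cut ending at $\bar h$ splits off a hexagon and leaves $\bar O$.

\begin{lem}\label{lem:local}
Let $D$ be a non-negative domain whose initial generator restricts to $E$ on a copy of $Q$. Suppose that $\partial D$ meets this copy only along the curves of the local model. Then $\partial D$ does not cross $d$ or $d'$, and $D|_Q$ is one of
\[0,\quad H,\quad \bar H,\quad A_1,\quad A_3,\quad A_2'.\]
The rotated statement holds for $E'$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:paths}, $\partial D$ has no part on $\gamma'$ or $\phi(\gamma')$. Its algebraic intersection with $d$ is zero, so the paths on $\gamma$ and $\phi(\gamma)$ either both cross $d$ or neither does. If both do, truncate them and regard $q$ as a point of the terminal generator. In either case $D$ has a single multiplicity $m\geq0$ at the ends of the $\rho_j$ on $d$, and a single multiplicity $m'\geq0$ on $d'$.

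Give each point in \eqref{eq:words} a \emph{weight} in $\Z^6$, namely the sum of the letters preceding it. Put $\Lambda=\rho_1+\rho_2+\rho_3$. Endpoints on $\delta$ have weight $0$, and endpoints on $\delta'$ have weight $\Lambda-\Lambda'$. The auxiliary arcs start in regions of multiplicity zero and cross only $\beta$-curves. Computing multiplicities along them gives
\begin{equation}\label{eq:weight}
\text{(initial weight)}-\text{(terminal weight)}=m\Lambda+m'\Lambda'.
\end{equation}
The weight of $E$ is $2\Lambda-\Lambda'$. Modulo $\Lambda-\Lambda'$, the bracketed points have the following weights, in order:
\begin{align*}
\phi(a)&:\ \rho_1,\ \ \Lambda,\ \ \rho_1';\\
\phi(\bar a)&:\ \rho_3',\ \ \rho_1+\rho_3',\ \ \Lambda+\rho_3',\ \ \Lambda,\ \ \Lambda+\rho_3,\ \ \rho_3+\rho_1',\ \ \rho_3;\\
\phi(\gamma)&:\ \rho_2,\ \ \rho_2+\rho_3',\ \ \rho_1+\rho_2+\rho_3',\ \ \Lambda+\rho_1+\rho_2+\rho_3'.
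\end{align*}
These are nonzero non-negative vectors. By \eqref{eq:weight}, the terminal weight is congruent to $(1-m-m')\Lambda$. There are two cases.

If $m+m'=1$, all terminal points are contact points. Let $j$ of the two arcs $a,\bar a$ use their endpoint on $\delta'$. Then \eqref{eq:weight} gives $(m,m')=(2-j,j-1)$. So $j=1$, with two choices of endpoints, or $j=2$. These give $A_1$, $A_3$ and $A_2'$.

If $m=m'=0$, the listed weights of the terminal points add up to $\Lambda$ or $\Lambda'$. No weight that mixes primed and unprimed letters can occur, so $q$ does not occur. Since $\gamma'$ keeps its contact point, the terminal generator is $E$, $h$ or $\bar h$. In the last two cases \eqref{eq:weight} determines which endpoint of the other arc is used. We obtain $0$, $H$ and $\bar H$.
\end{proof}

The collar $Q_i$ at an index that is not summed is simpler. There $\phi(\gamma)$ winds once, crosses $\gamma$ at a point $u$, and winds once more before leaving. Consider a non-negative domain starting at $u$. If its paths left the collar, its multiplicity along $d_i$ would be $-1$. So its restriction is either $0$ or the annulus $A$ between $d_i$ and the first loop. This annulus has an acute corner at the contact point and an obtuse corner at $u$. Both of its cuts exit through $d_i$.

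We can now define the chain. Put $e_i=E_i+E_i'$ if $i$ is summed and $e_i=u\in Q_i$ otherwise. Let $h_0$ be the point $h$ on $a_0$, and set
\[b=h_0\,e_1\cdots e_k,\]
expanded as a sum of generators. Call a domain a \emph{page domain} if it is the union of $P$, the annulus $O\subset Q_0$, and one of $A_1,A_2,A_3,A$ in each $Q_i$ with $i\geq1$. A page domain goes from a term of $b$ to $\x_\xi$.

\begin{lem}\label{lem:global}
Every non-negative domain starting at a term of $b$ is a disjoint union of embedded pieces of three kinds:
\begin{itemize}
\item a page domain, which has index $1$;
\item one of the hexagons $H,\bar H,H',\bar H'$ in some $Q_i$, which has index $1$;
\item a surface containing some $R$ of type \textup{(B)}, which has index at most $0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $D$ be such a domain. If $i\geq1$ is not a root, no other arcs enter $Q_i$. By Lemma \ref{lem:local} and the discussion of collars, the paths of $\partial D$ on the arcs with index $i$ stay in $Q_i$.

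Let $r$ be the root of $R$. Then $\partial D\cap R$ consists of initial segments of $\gamma_r'\cap R$ and of its image under $\phi$. Suppose one of these segments is the whole arc. Since $\partial D$ has zero algebraic intersection with $d_r'$, the other is the whole arc or is empty. Let $\zeta\in H_1(\bar R)$ be the class of $\gamma_r'\cap R$. Then one of $\zeta$, $\phi_*\zeta$, $\zeta-\phi_*\zeta$ vanishes, contrary to the choice of $\gamma_r'$. So the paths do not return to $Q_r$, and Lemma \ref{lem:local} applies there too.

In $Q_0$ the boundary now lies on $a_0\cup\phi(a_0)$. These arcs meet only at $h_0$ and the contact point, so $D|_{Q_0}$ is $0$, $O$ or $O'$.

Hence $D$ is constant on $P$ and on each $R$, with value $0$ or $1$. The value is $0$ on surfaces of type (A). No local domain covers both $d$ and $d'$, which gives the three kinds of pieces.

By Lipshitz's formula \cite[Corollary 4.10]{Lip}, the index of an embedded piece is its Euler characteristic plus its number of obtuse corners. For a page domain this is $(1-k)+k=1$. A piece containing $R$ has at most one obtuse corner on each boundary circle, so its index is at most $2-2\operatorname{genus}(R)\leq0$.
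\end{proof}

\subsection{Counting the planar curves}
All domains in Lemma \ref{lem:global}, and all their subdomains, have multiplicities $0$ and $1$. They therefore satisfy the boundary injectivity criterion of \cite[\S3]{Lip}; see also \cite[Proposition 3.9]{OS1}. After a generic perturbation of the curves, they are regular for a split complex structure. A nearby generic structure gives the same counts.

A connected piece of index at most $0$ has no holomorphic representative. So only single hexagons and page domains contribute to $\partial_\hbar b$.

Each hexagon has one representative by the Riemann mapping theorem, and it has $J_+=0$. The hexagons take both $E_i$ and $E_i'$ to $h+\bar h$, so their contributions cancel.

A curve in a page domain has one nontrivial component, which is planar with $k+1$ boundary circles. The initial generator has $k+1$ cycles on the arcs that move. So \eqref{eq:J} gives $J_+=(k-1)+(k+1)=2k$. The next lemma completes the proof of Proposition \ref{prop:chain}.

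\begin{lem}\label{lem:count}
The total number of holomorphic curves in all page domains is odd.
\end{lem}

\begin{proof}
For $k=0$ the page domain is a bigon, so let $k\geq1$. Projection to $\Sigma$ identifies the source of a curve with a page domain, slit along an initial segment of one cut at each obtuse corner.

\emph{The parameter space.} The cuts that exit $Q_i$ run through $P$ and end on the boundary circle in $Q_0$. Indeed, $\gamma_i$ must cross $\phi(a_0)$ to reach $\delta_0$, and $\phi(\gamma_i)$ must cross $a_0$.

For a collar, the possible slits form an interval, running from a long $\alpha$-slit to a long $\beta$-slit. For a summed index, \eqref{eq:annuli} gives three intervals. We join them in the order $A_1,A_2,A_3$ at the two \emph{junctions}, where the slit annulus degenerates to $O$ or to $\bar O$. The result is again an interval from a long $\alpha$-slit to a long $\beta$-slit.

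Parametrize the $i$th interval by $s_i$. Let $|s_i|\leq1$ correspond to slits inside $Q_i$, let $s_i<-1$ correspond to longer $\alpha$-slits, and let $s_i>1$ correspond to longer $\beta$-slits. Let $\mathcal S\subset\R^k$ be the set of parameters for which the slits are pairwise disjoint and do not reach the boundary circle in $Q_0$. It is bounded and open, and it contains $0$.

\emph{The period map.} For $s\in\mathcal S$ let $F_s$ be the slit surface. Let $I_i^\alpha$ and $I_i^\beta$ be the unions of the $\alpha$-edges and of the $\beta$-edges on its $i$th boundary circle, for $0\leq i\leq k$. Let $v_s$ be the bounded harmonic function that is $0$ on $\alpha$-edges and $1$ on $\beta$-edges. Let $\Phi_i(s)$ be its flux across a curve parallel to the $i$th circle.

A map from $F_s$ to the strip with the required boundary conditions exists exactly when $v_s$ has a single-valued conjugate, and it is then unique up to translation. So the curves to be counted are the zeros of
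\[\Phi=(\Phi_1,\dots,\Phi_k)\colon\mathcal S\to\R^k.\]
The map $\Phi$ is continuous. At a junction this holds because $F_s$ converges, in the sense of Carath\'eodory, to the component that remains when the hexagon pinches off.

There are no zeros at junctions, since they would be curves of index at most $0$. Elsewhere $\Phi$ is the finite-dimensional reduction of the Cauchy--Riemann equation: the slit lengths parametrize the maps to $\Sigma$, and the $k$ fluxes are the obstruction to the map to the strip. So regular curves are nondegenerate zeros. It suffices to show that $\Phi$ has degree one.

\emph{The degree.} For disjoint closed unions of edges $I$ and $I'$, let $\E(I,I')\geq0$ be the flux through $I'$ of the harmonic measure of $I$. This quantity is symmetric and increases with the surface. It is at most the Dirichlet energy of any function equal to $1$ on $I$ and $0$ on $I'$. With a suitable sign convention for $\Phi_i$,
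\[\Phi_i=\sum_{j\neq i}\big(\E(I_i^\beta,I_j^\alpha)-\E(I_i^\alpha,I_j^\beta)\big).\]
Put $\varsigma_i=1$ if $s_i>1$, put $\varsigma_i=-1$ if $s_i<-1$, and put $\varsigma_i=0$ otherwise, including for $i=0$. Then
\begin{equation}\label{eq:flux}
\sum_i\varsigma_i\Phi_i=\sum_{i\neq j}(\varsigma_i-\varsigma_j)\,\E(I_i^\beta,I_j^\alpha).
\end{equation}
If a coefficient on the right is negative, then $\varsigma_i=-1$ or $\varsigma_j=1$. So one of the two sets consists of fixed edges inside its own piece $Q_i$ or $Q_j$, while the other set lies outside that piece. A fixed cutoff function bounds such a term uniformly.

As $s$ tends to $\partial\mathcal S$, some $I_i^\beta$ approaches some $I_j^\alpha$ with $i\neq j$. Here $i=0$ or $\varsigma_i=1$, and $j=0$ or $\varsigma_j=-1$. So the coefficient of this pair is at least $1$. Near the point of contact, $F_s$ contains a quadrant minus a disc of radius $\varepsilon\to0$, with one side on each set. Hence $\E(I_i^\beta,I_j^\alpha)$ grows at least like a multiple of $\log(1/\varepsilon)$.

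Thus \eqref{eq:flux} tends to $+\infty$ at $\partial\mathcal S$. Outside a compact subset of $\mathcal S$, therefore, $s_i\Phi_i(s)>0$ for some $i$. So the zeros of the homotopy $(1-t)\Phi(s)+ts$ stay in a compact set, and $\Phi$ has degree one.
\end{proof}

\section{Examples}\label{sec:ex}

Fix $k\geq0$ and $G\geq\max\{k,1\}$. Let $P$ be a planar surface with $k+1$ boundary components, and let $R$ have genus $G$ and one boundary component. We attach a copy of $R\times S^1$ to each boundary torus of $P\times S^1$ through a layer $[0,1]\times T^2$, and define a contact form $\lambda$ as follows.

On $P\times S^1$ put $\lambda=d\theta_2+\sigma_P$. Here $d\sigma_P>0$, and near each boundary circle $\sigma_P=f\,d\theta_1$ with $f=1$ on the boundary. On $R\times S^1$ put $\lambda=2\,d\vartheta_2+\sigma_R$. Here $d\sigma_R>0$, and near $\partial R$ we have $\sigma_R=f\,d\vartheta_1$ with $f=1$ on the boundary. Glue $R\times S^1$ to the layer by
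\[\vartheta_1=\theta_1+\theta_2,\qquad\vartheta_2=-\theta_2 .\]
On the layer put $\lambda=f_1\,d\theta_1+f_2\,d\theta_2$, where $(f_1,f_2)$ is a convex arc turning clockwise. It leaves $(1,1)$ in the direction $(1,0)$ and arrives at $(1,-1)$ in the direction $(-1,-1)$. The function $f_1$ has its only critical point where $f_2=0$.

These forms fit together into a contact form on a closed manifold $Y_{k,G}$. Across each layer, the Reeb direction turns from the fiber $\partial_2$ of $P\times S^1$, through $\partial_1$, to the fiber $\partial_1-\partial_2$ of $R\times S^1$.

The tori $\{f_2=0\}$ are interface tori, and the level sets of $\theta_2$ and $\vartheta_2$ are pages. So $Y_{k,G}$ is a planar $k$-torsion domain whose planar piece is not glued to itself.

\begin{lem}\label{lem:kappa}
The form $\lambda$ satisfies $\kappa(\lambda)\geq k$.
\end{lem}

\begin{proof}
Suppose that a surface $F$ of genus $g$ spans $p\geq1$ closed orbits, with $g+p-1<k$. Then $g<G$.

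Cut $Y_{k,G}$ along tori $T_0,\dots,T_k$ parallel to the boundary of $P\times S^1$, transverse to $F$ and disjoint from $\partial F$. This leaves a copy of $P\times S^1$ and $k+1$ \emph{arms}, each diffeomorphic to $R\times S^1$. Let $l_i,\mu\in H_1(T_i)$ be the classes of the $\theta_1$-circle and the $\theta_2$-circle.

Each closed orbit in the $i$th arm is homotopic to a nonzero class in the cone spanned by $\mu$ and $l_i-\mu$. Let the sum of these classes, over the boundary circles of $F$ in that arm, be
\[z_i=n_i\mu+v_i(l_i-\mu),\qquad n_i,v_i\geq0.\]

Map $Y_{k,G}$ to the closed surface $R/\partial R$ by projecting the $i$th copy of $R\times S^1$ and collapsing everything else. Closed orbits go to points, so $F$ yields a map from a closed surface of genus $g$. Its degree is zero because $g<G$. Up to sign, the class of $F\cap T_i$ differs from $z_i$ by this degree times $[\partial R]=l_i$. So that class is $z_i$.

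The part of $F$ in $P\times S^1$ now gives a relation
\[n\mu+\sum_iz_i=0\quad\text{in }H_1(P\times S^1),\]
where $n\geq0$ is the total multiplicity of the boundary orbits in this piece. The only relation among $\mu,l_0,\dots,l_k$ is $\sum l_i=0$. So all the $v_i$ equal a common value $v$, and $n+\sum n_i=(k+1)v$. If $v=0$, then $F$ has no boundary. Hence $v>0$, and every arm contains a boundary circle of $F$. This gives $p\geq k+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:values}]
The first bullet point of Theorem \ref{thm:main} gives $\hat c=0$ and $\ord\leq k$ for $(Y_{k,G},\ker\lambda)$. The third bullet point and Lemma \ref{lem:kappa} give $\ord\geq k$. Since $b_1(Y_{k,G})\geq2G$, infinitely many diffeomorphism types occur as $G$ varies.
\end{proof}

By Theorem \ref{thm:cob}, no exact cobordism has concave end $Y_{k,G}$ and convex end $Y_{l,G'}$ when $l<k$. Heegaard Floer theory therefore obstructs exact cobordisms between manifolds whose contact classes both vanish.

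\end{document}
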